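\documentclass{amsart}

\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[Curvature of the fibers of a collapse]{The fibers of a collapsing sequence of Riemannian manifolds are almost nonnegatively curved}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C21, 53C23}
\keywords{Collapse, fibration theorem, almost nonnegative curvature, noncritical maps, spaces of directions}

\begin{abstract}
When Riemannian manifolds $M_j$ collapse to a closed Riemannian manifold under a lower sectional curvature bound, Yamaguchi's theorem makes $M_j$ a fiber bundle over the limit.
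We prove that, after a $C^0$-small change of the metric of $M_j$, the total space and all the fibers have a uniform lower sectional curvature bound.
For an arbitrary limit space, we prove that the regular fibers and the small metric spheres in $M_j$ carry metrics of almost nonnegative curvature.
In particular, almost nonnegative curvature in the generalized sense is the same as almost nonnegative curvature.
This answers a question of Kapovitch, Petrunin and Tuschmann.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Consider a sequence $M_j$ of $n$-dimensional Riemannian manifolds with sectional curvature $\ge-1$ converging in the Gromov-Hausdorff topology to a space of dimension $k<n$.
To recover $M_j$ from its limit, one has to know what has been collapsed.
The starting point of the theory is the following result.

\begin{thm}[Yamaguchi \cite{Y1}]\label{thm:yam}
Let $M_j$ be closed $n$-dimensional Riemannian manifolds with $\sec\ge-1$ converging to a closed Riemannian manifold $B$ of dimension $1\le k<n$.
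Then, for large $j$, there is a fiber bundle $f_j:M_j\to B$ which is an $\varepsilon_j$-approximation and an $\varepsilon_j$-almost Riemannian submersion, where $\varepsilon_j\to0$.
\end{thm}

If the curvature is also bounded above, then the fibers can be chosen with bounded second fundamental form.
By the Gauss equation they are almost flat (\cite{Fk}, \cite{CFG}), and the theory of collapse with bounded curvature rests on this fact.
Under a lower bound alone, the fibers ought to have almost nonnegative curvature.
Recall that a closed manifold is \textit{almost nonnegatively curved} if for every $\varepsilon>0$ it has a metric with $\sec\cdot\diam^2\ge-\varepsilon$.
Every such manifold occurs as a fiber, as one sees by taking products.

The difficulty with the converse is that $f_j$ is made of distance functions, whose Hessians are bounded on one side only.
The Gauss equation therefore gives no lower bound for the curvature of a fiber.
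For this reason, Fukaya and Yamaguchi \cite{FY} and Kapovitch, Petrunin and Tuschmann \cite{KPT} worked with a neighborhood of the fiber instead of the fiber itself.
The latter authors called a manifold \textit{almost nonnegatively curved in the generalized sense} if it is the fiber of a collapse to a Euclidean space (see Definition \ref{dfn:gen}).
They asked in \cite[\S1]{KPT} whether such a manifold must be almost nonnegatively curved.

Several weaker properties of the fibers are known.
Their fundamental groups are virtually nilpotent (\cite{FY}, \cite{KPT}).
Petrunin \cite{Pt} obtained integral curvature estimates for fibers of smoothed distance maps.
Fujioka \cite{Fj} proved, in the setting of Alexandrov spaces \cite{Y2}, that the fibers have Hausdorff dimension $n-k$ and that their intrinsic and extrinsic metrics are almost the same.
He also proved local triviality under a volume assumption, which was recently removed by Jiang and Yao \cite{JY}.
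None of these results bounds the curvature of a fiber pointwise.
Our main theorem provides such a bound.

\begin{thm}\label{thm:main}
Let $(M_j,g_j)$ and $B$ be as in Theorem \ref{thm:yam}, and suppose that there are $\mu_j$-approximations $M_j\to B$, where $\mu_j\to0$.
Then, for large $j$, there are a smooth fiber bundle $f_j:M_j\to B$ as in Theorem \ref{thm:yam} and a Riemannian metric $\hat g_j$ on $M_j$ such that
\begin{enumerate}
\item $e^{-\varepsilon_j}g_j\le\hat g_j\le e^{\varepsilon_j}g_j$, where $\varepsilon_j\to0$;
\item $(M_j,\hat g_j)$ has $\sec\ge-C$;
\item every fiber $F$ of $f_j$ is connected, and the Riemannian metric induced on it by $\hat g_j$ satisfies
\[\sec_F\ge-C,\qquad\diam F\le C\mu_j.\]
\end{enumerate}
Here $C$ is a positive constant depending only on $B$.
\end{thm}

In particular, $\sec_F\cdot(\diam F)^2\ge-C^3\mu_j^2$.
Note that the lower bound in (3) holds without rescaling, and for all the fibers at once.

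In general, the limit is an Alexandrov space with singularities.
Near a sufficiently strained point, $M_j$ is still a product, whose fiber is called the \textit{regular fiber} (see \S\ref{sec:str}).
Near a singular point there need not be a fibration, and the local topology of $M_j$ is that of a small metric ball.
We obtain almost nonnegative curvature in both cases.

\begin{thm}\label{thm:gen}
Let $(M_j,p_j)$ be complete $n$-dimensional Riemannian manifolds with $\sec\ge-1$ converging to a $k$-dimensional Alexandrov space $(X,p)$.
\begin{enumerate}
\item Suppose that $1\le k<n$ and that $p$ has a $(k,\delta)$-strainer with length $>\ell$, where $\delta<\delta(n)$ and $\ell\le1$.
Then, for large $j$, the regular fiber $F_j$ over $p$ has a Riemannian metric such that
\[\sec_{F_j}\ge-C(n)\ell^{-2},\qquad\diam F_j\to0.\]
\item Suppose that $2\le k\le n$, and let $p$ be arbitrary.
Then, for every sufficiently small $r>0$ and large $j$, the ball $\bar B(p_j,r)$ is isotopic to a smooth compact domain $U_j\subset M_j$ which has a Riemannian metric with strictly convex boundary such that
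\[\sec_{U_j}\ge-\varepsilon_j,\qquad\sec_{\partial U_j}\ge-\varepsilon_j,\qquad\varepsilon_j\to0.\]
With their intrinsic metrics, $U_j$ converges to the closed unit ball in the tangent cone at $p$, and $\partial U_j$ converges to the space of directions $\Sigma_p$.
\end{enumerate}
\end{thm}

Part (1) settles the question mentioned above.

\begin{cor}\label{cor:kpt}
A closed manifold is almost nonnegatively curved in the generalized sense if and only if it is almost nonnegatively curved.
\end{cor}

According to \cite[Theorem C]{KPT}, every almost nonnegatively curved manifold has a finite cover that fibers over a nilmanifold, with a simply connected fiber which is almost nonnegatively curved in the generalized sense.
Hence we obtain the following counterpart of the structure theorem of Cheeger and Gromoll \cite{CG}.

\begin{cor}\label{cor:cg}
A finite cover of an almost nonnegatively curved manifold $M$ is a fiber bundle over a nilmanifold whose fiber $F$ is simply connected and almost nonnegatively curved.
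In particular, the universal cover of $M$ is diffeomorphic to the product of $F$ and a Euclidean space.
\end{cor}

Part (2) of Theorem \ref{thm:gen} can be applied again to the sequence $\partial U_j$.
By induction we get:

\begin{cor}\label{cor:dir}
If a $k$-dimensional Alexandrov space is a limit of $n$-dimensional Riemannian manifolds with $\sec\ge-1$, then each of its iterated spaces of directions of dimension $l\ge1$ is a limit of closed $(l+n-k)$-dimensional Riemannian manifolds with $\sec\ge-\varepsilon_j$, where $\varepsilon_j\to0$.
\end{cor}

For $k=n$, Kapovitch \cite{K1} proved that the iterated spaces of directions are limits of spheres with a uniform lower curvature bound.
He applied the Gauss equation to level sets of strictly concave functions lifted from the limit.
In the collapsing case, such lifts are concave only in some directions (see \cite{K2}), and a small ball in $M_j$ may carry no strictly concave function at all.

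We now describe the idea of the proofs.
The second fundamental form of a fiber is unbounded, but it is large only where some semiconcave function is very concave.
More precisely, we find a $C^1$-small function $Q$ on $M_j$ such that the nonnegative tensor $P=\lambda g-\Hess Q$ dominates the second fundamental forms of all the fibers, where $\lambda$ is independent of $j$.
We then replace $g$ by
\begin{equation}\label{eq:main}
\hat g=e^{2\tau Q}(g+a\,dQ\otimes dQ)
\end{equation}
for suitable constants $a$ and $\tau$.
The term $a\,dQ\otimes dQ$ creates positive curvature quadratic in $P$, which absorbs the negative terms in the Gauss equation.
This leaves an error linear in $P$, which is absorbed by the conformal factor.
What remains is bounded.

Some of the ingredients have appeared before.
The map $f_j$ is constructed by the embedding method of \cite{Fk} and \cite{Y1}.
The angle conditions in \S\ref{sec:nc} are those of Perelman's noncritical maps \cite{P}, and the Gauss equation for similar systems of semiconcave functions was used in \cite{Pt}.
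Jiang and Yao \cite{JY} add a semiconcave function with small Lipschitz constant to the components of Fujioka's map in order to make them semiconcave; our $Q$ plays a related role.
Making a boundary convex by a conformal change is a familiar device in geometric analysis (see \cite{W} for instance).

\begin{rem}\label{rem:main}
All our curvature computations are inequalities between curvature operators.
Thus, if the curvature operators of $M_j$ are $\ge-1$, then Theorems \ref{thm:main} and \ref{thm:gen} hold with sectional curvature replaced by curvature operator.
On the other hand, the proofs use the smoothness of $M_j$.
For fibers in Alexandrov spaces, we obtain a curvature bound only when the ambient space is itself a limit of Riemannian manifolds (Corollary \ref{cor:alex}).
\end{rem}

The paper is arranged as follows.
In \S\ref{sec:note}, we fix notation.
In \S\ref{sec:pre}, we collect curvature formulas and facts on smoothing and strainers.
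In \S\ref{sec:def}, we estimate the curvature of the metric \eqref{eq:main}.
In \S\ref{sec:con}, we construct $f_j$ and $Q$ and prove Theorem \ref{thm:main}.
In \S\ref{sec:nc}, we treat fibers of noncritical maps and prove Theorem \ref{thm:gen}(1) and Corollary \ref{cor:kpt}.
In \S\ref{sec:sing}, we prove Theorem \ref{thm:gen}(2).

\section{Notation and conventions}\label{sec:note}

The manifolds $M_j$ and $B$ are connected and have no boundary.
The distance between $x$ and $y$ is written $|xy|$, and the intrinsic distance of a submanifold $N$ is written $|xy|_N$.
A lower curvature bound on a one-dimensional manifold is regarded as vacuous.

The letter $C$ stands for various positive constants.
They depend only on $B$ in \S\ref{sec:con}, only on $k$ and $\varepsilon$ in \S\ref{sec:sys}, and only on $n$ elsewhere.
As in \cite{Fj}, $\varkappa(\delta)$ stands for various positive functions depending only on $n$ that tend to $0$ with $\delta$, and $\delta$ is assumed to be sufficiently small.
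Lower bounds $\ell$ for the lengths of strainers are at most $1$.
We write $o(1)$ for quantities that tend to $0$ as $j\to\infty$, uniformly in the points under consideration.

Inequalities between symmetric bilinear forms are inequalities between the associated quadratic forms.
We abbreviate $dQ\otimes dQ$ to $dQ^2$.

\section{Preliminaries}\label{sec:pre}

\subsection{Curvature formulas}\label{sec:curv}

For symmetric bilinear forms $S$, $T$ on a vector space $V$, define a symmetric bilinear form $S\wedge T=T\wedge S$ on $\Lambda^2V$ by
\begin{align*}
(S\wedge T)(x\wedge y,z\wedge w):=\tfrac12\bigl\{&S(x,z)T(y,w)+T(x,z)S(y,w)\\
&-S(x,w)T(y,z)-T(x,w)S(y,z)\bigr\}.
\end{align*}
Up to a positive factor, this is the restriction of $S\otimes T$ to skew-symmetric tensors.
Hence
\begin{equation}\label{eq:pos}
S\ge0,\ T\ge0\quad\Longrightarrow\quad S\wedge T\ge0.
\end{equation}
Adding the inequalities $(P\pm S)\wedge(P\pm S)\ge0$, we also get
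\begin{equation}\label{eq:dom}
-P\le S\le P\quad\Longrightarrow\quad S\wedge S\ge-P\wedge P.
\end{equation}

We regard the curvature tensor $R_g$ of a metric $g$ as a symmetric bilinear form on bivectors, so that $R_g=g\wedge g$ for the unit sphere.
Thus $\sec\ge-\kappa$ means that $R_g\ge-\kappa\,g\wedge g$ on decomposable bivectors.

Let $N$ be a submanifold of $M$ with second fundamental form $\II(x,y)=(\nabla_xy)^\perp$, and let $\{e_\alpha\}$ be an orthonormal basis of its normal space.
Then, on $TN$, we have
\begin{gather}
R_N=R_M+\sum_\alpha\langle\II,e_\alpha\rangle\wedge\langle\II,e_\alpha\rangle,\label{eq:gauss}\\
\Hess_Nh=\Hess h+\langle\II,\nabla h\rangle\label{eq:hess}
\end{gather}
for every smooth function $h$ on $M$.
Under a conformal change $\hat g=e^{2\phi}g$, we have
\begin{equation}\label{eq:conf}
e^{-2\phi}R_{\hat g}=R_g-2(\Hess\phi-d\phi^2)\wedge g-|d\phi|^2g\wedge g.
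\end{equation}
If $S$ is the shape operator of the boundary of a domain with outward unit normal $e$, with the sign that makes it positive for a Euclidean ball, then the shape operator for $\hat g$ is
\begin{equation}\label{eq:shape}
\hat S=e^{-\phi}\bigl(S+d\phi(e)\,\mathrm{id}\bigr).
\end{equation}

\subsection{Smoothing of distance functions}\label{sec:smooth}

A function is \textit{$\lambda$-concave} if its second derivative along every unit speed geodesic is at most $\lambda$ in the sense of distributions.
If $M$ has $\sec\ge-1$ and $A\subset M$ is closed, then $|A\cdot|$ is $(\coth\rho)$-concave where $|A\cdot|>\rho$.
For a semiconcave function $h$, let $\partial h(y)\subset T_yM$ be the convex hull of the limits of gradients of $h$ at points tending to $y$.
For $h=|A\cdot|$, this is the convex hull of the negatives of the directions of shortest paths from $y$ to $A$.

We use the following standard properties of Riemannian convolution.
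See \cite{GW} for (1) and \cite{GS} for (2).

\begin{lem}\label{lem:smooth}
Let $h_1,\dots,h_m$ be functions defined near a compact set $K\subset M$, where $h_i$ is $\lambda_i$-concave.
For every $\eta>0$, there are smooth functions $\tilde h_i$ near $K$ such that
\begin{enumerate}
\item $|\tilde h_i-h_i|<\eta$ and $\Hess\tilde h_i\le(\lambda_i+\eta)g$ on $K$;
\item for each $x\in K$ there is $y$ with $|xy|<\eta$ such that, for all $i$, the parallel translate of $\nabla\tilde h_i(x)$ to $y$ is $\eta$-close to $\partial h_i(y)$.
\end{enumerate}
\end{lem}

When we smooth functions on $M_j$, the number $\eta$ is chosen after $j$ and is as small as we please.

The next lemma is the smooth case of the argument in \cite[11.11]{BGP} and \cite[\S6.1]{Fj}.

\begin{lem}\label{lem:chord}
Let $N$ be a compact submanifold of $M$ without boundary and let $\alpha<\pi/2$.
Suppose that for any distinct $x,y\in N$, some shortest path from $x$ to $y$ makes an angle $\le\alpha$ with $T_xN$.
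Then $N$ is connected and $|xy|_N\le|xy|/\cos\alpha$ for all $x,y\in N$.
\end{lem}

\begin{proof}
Fix $x,y\in N$ and $0<c<\cos\alpha$.
Let $z$ be a minimum point of $|\cdot y|+c|x\cdot|_N$ on the component of $N$ containing $x$.
If $z\neq y$, the first variation formula gives a direction in $T_zN$ in which $|\cdot y|$ decreases at rate at least $\cos\alpha$.
This contradicts minimality.
Hence $z=y$ and $c|xy|_N\le|xy|$.
\end{proof}

\subsection{Strainers and regular fibers}\label{sec:str}

We refer to \cite{BGP} and \cite[\S3]{Fj} for this material.
A \textit{$(k,\delta)$-strainer} at a point $p$ of a space with curvature $\ge-1$ is a collection $\{(a_i,b_i)\}_{i=1}^k$ such that the comparison angles $\tilde\angle a_ipb_i$ exceed $\pi-\delta$, and those between points with different indices exceed $\pi/2-\delta$.
Its \textit{length} is the least of the distances from these points to $p$.
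Its \textit{distance coordinate} is $\varphi=(|a_1\cdot|,\dots,|a_k\cdot|)$.
If the length is $>\ell$, then the following hold on $B(p,10\ell\delta)$.
\begin{itemize}
\item[(S1)] Any directions to $a_1,\dots,a_k$ are orthogonal up to $\varkappa(\delta)$, and any directions to $a_i$ and $b_i$ are opposite up to $\varkappa(\delta)$.
\item[(S2)] $\bigl||a_iy|-|a_ix|+|xy|\cos\angle a_ixy\bigr|\le\varkappa(\delta)|xy|$ for any shortest paths $xa_i$, $xy$.
\item[(S3)] If $k$ is the dimension of the space, then $\varphi$ is a $(1+\varkappa(\delta))$-bi-Lipschitz embedding.
\end{itemize}

Suppose now that we are in the situation of Theorem \ref{thm:gen}(1).
Lift the strainer to $M_j$ and let $\varphi_j$ be the distance coordinate of the lift.
Let $u:B(p_j,\ell\delta)\to\mathbb R^k$ be any $C^1$ map such that $u-\varphi_j$ is $\varkappa(\delta)$-Lipschitz.
A smoothing of $\varphi_j$ has this property by (S1).
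Yamaguchi's maps, written in the coordinate $\varphi$, satisfy the same Lipschitz condition (cf.\ \cite[Remark 4.3]{Fj}).
By (S1), $u$ is a submersion.
If $u(x)=u(p_j)$, then (S3) for $X$ gives
\[(1-\varkappa(\delta))|p_jx|-o(1)\le|\varphi_j(x)-\varphi_j(p_j)|\le\varkappa(\delta)|p_jx|.\]
Thus $F_j:=u^{-1}(u(p_j))$ is a closed manifold contained in an $o(1)$-neighborhood of $p_j$.
This is the \textit{regular fiber} over $p$.
The condition on $u$ is convex, so linear interpolation shows that the diffeomorphism type of $F_j$ does not depend on $u$.

\begin{dfn}[{\cite[\S1]{KPT}}]\label{dfn:gen}
A closed manifold $F$ is \textit{almost nonnegatively curved in the generalized sense} if, for some $k\ge0$, there are complete metrics $g_j$ on $F\times\mathbb R^k$ and points $p_j$ such that
\begin{enumerate}
\item $\sec\ge-1/j$ on $B(p_j,j)$;
\item $(F\times\mathbb R^k,g_j,p_j)$ converges to $(\mathbb R^k,0)$;
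\item the regular fibers over $0$ are diffeomorphic to $F$ for large $j$.
\end{enumerate}
\end{dfn}

\section{Deformation of a metric by a semiconcave function}\label{sec:def}

In this section, we show that negative curvature dominated by the concavity of a function can be removed by the deformation \eqref{eq:main}.
No upper bound on the tensor $P$ below is assumed.
In the applications, $N$ is a submanifold and $R_0$ is the restriction of the ambient curvature tensor.

\begin{prop}\label{prop:def}
Let $Q$ be a smooth function on a Riemannian manifold $(N,g)$ and let $\lambda,a,b\ge0$ be constants such that
\[P:=\lambda g-\Hess Q\ge0,\qquad a|dQ|^2\le1.\]
Let $R_0$ be a symmetric bilinear form on $\Lambda^2TN$ such that
\begin{equation}\label{eq:hyp}
R_g\ge R_0-\frac a2P\wedge P-bP\wedge g.
\end{equation}
Put $\tau:=a\lambda+b$ and $\hat g:=e^{2\tau Q}(g+a\,dQ^2)$.
Then
\[R_{\hat g}\ge e^{2\tau Q}R_0-e^{-2\tau Q}\bigl(2\tau\lambda+\tau^2|dQ|^2\bigr)\,\hat g\wedge\hat g.\]
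In particular, if $R_0\ge-\kappa\,g\wedge g$ on decomposable bivectors, where $\kappa\ge0$, then
\begin{equation}\label{eq:sec}
\sec_{\hat g}\ge-e^{-2\tau Q}\bigl(\kappa+2\tau\lambda+\tau^2|dQ|^2\bigr).
\end{equation}
If $R_0\ge-\kappa\,g\wedge g$ on all bivectors, then the same bound holds for the curvature operator of $\hat g$.
\end{prop}

\begin{proof}
Set $H:=\Hess Q$, $g_1:=g+a\,dQ^2$ and $W:=1+a|dQ|^2\in[1,2]$.
The metric $g_1$ is induced on the graph of $\sqrt a\,Q$ in $N\times\mathbb R$.
The second fundamental form of this graph with respect to the upward unit normal is $\sqrt{a/W}\,H$, and the vertical component of that normal is $W^{-1/2}$.
Therefore \eqref{eq:gauss}, and \eqref{eq:hess} applied to the height function, give
\[R_{g_1}=R_g+\frac aWH\wedge H,\qquad\Hess_{g_1}Q=\frac1WH.\]
By \eqref{eq:conf}, we obtain
\[e^{-2\tau Q}R_{\hat g}=R_g+\frac aWH\wedge H-\frac{2\tau}WH\wedge g_1+2\tau^2dQ^2\wedge g_1-\tau^2|dQ|_{g_1}^2\,g_1\wedge g_1.\]
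Since $H=\lambda g-P$ and $g\le g_1$, it follows from \eqref{eq:pos} that
\[H\wedge H\ge P\wedge P-2\lambda P\wedge g,\qquad-H\wedge g_1\ge P\wedge g-\lambda\,g_1\wedge g_1.\]
Moreover, $dQ^2\wedge g_1\ge0$ and $|dQ|_{g_1}\le|dQ|$.
Hence
\begin{align*}
e^{-2\tau Q}R_{\hat g}&\ge R_g+\frac aWP\wedge P+\frac{2(\tau-a\lambda)}WP\wedge g-\bigl(2\tau\lambda+\tau^2|dQ|^2\bigr)g_1\wedge g_1\\
&\ge R_0-\bigl(2\tau\lambda+\tau^2|dQ|^2\bigr)g_1\wedge g_1,
\end{align*}
where we used $W\le2$ and \eqref{eq:hyp}.
The assertions follow because $g\wedge g\le g_1\wedge g_1=e^{-4\tau Q}\hat g\wedge\hat g$.
\end{proof}

\section{Construction of the fibration and the metric}\label{sec:con}

In this section, we prove Theorem \ref{thm:main}.
The proof does not use Theorem \ref{thm:yam}.
We embed $B$ in a Euclidean space by distance functions, in such a way that it has a normal field with positive components.
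The tangential part of the lifted map will be $f_j$, and its component along this normal field will be $Q$.

\subsection{An embedding with a positive normal field}\label{sec:emb}

Fix $s>0$ such that $4s$ is less than the injectivity radius of $B$.
Let $\chi:[0,\infty)\to\mathbb R$ be a smooth function which is constant on $[0,s]$ and on $[4s,\infty)$ and has positive derivative in between.
The functions $\chi(|a\cdot|)$, $a\in B$, are smooth and separate points, and their gradients at any point realize all directions.
By compactness, we can choose $a_1,\dots,a_m\in B$ such that
\[\Phi=(\phi_1,\dots,\phi_m):B\to\mathbb R^m,\qquad\phi_i:=\chi(|a_i\cdot|),\]
is an embedding and every tangent vector of $B$ is a linear combination of the $\nabla\phi_i$ with nonnegative coefficients.

Applying the last property to $-\sum_i\nabla\phi_i$, we get at each point a linear relation among the $\nabla\phi_i$ with positive coefficients.
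In other words, every normal space of $\Phi(B)$ meets the open positive orthant.
By a partition of unity and a rescaling, we obtain a smooth map $\nu=(\nu_1,\dots,\nu_m):B\to\mathbb R^m$ such that
\begin{equation}\label{eq:nu}
\sum_i\nu_i\nabla\phi_i=0,\qquad\nu_i\ge3.
\end{equation}

Let $\pi:T\to B$ be the normal projection of a tubular neighborhood $T$ of $\Phi(B)$, so that $\pi\circ\Phi=\mathrm{id}$.
Define $q:T\to\mathbb R$ by
\[q(z):=\bigl\langle z-\Phi(\pi(z)),\nu(\pi(z))\bigr\rangle.\]
Along $\Phi(B)$, we have $q=0$ and $\nabla q=\nu$.
After shrinking $T$, we may assume that $\pi$ and $q$ have bounded first and second derivatives and that
\begin{equation}\label{eq:q}
\partial_iq\ge2\quad\text{on }T\text{ for all }i.
\end{equation}
All these choices depend only on $B$.

\subsection{The fibration}\label{sec:fib}

Let $\theta_j:M_j\to B$ be the given $\mu_j$-approximation and let $a_i^j\in M_j$ be a lift of $a_i$.
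The function $\chi(|a_i^j\cdot|)$ is $C$-Lipschitz and $C$-concave on all of $M_j$, because $\chi'\ge0$ and $\chi$ is constant near $0$.
Let $\phi_i^j$ be its smoothing given by Lemma \ref{lem:smooth} with $\eta\le\mu_j$.
Then $|\nabla\phi_i^j|\le C$ and
\begin{equation}\label{eq:Pi}
P_i:=\lambda_0g_j-\Hess\phi_i^j\ge0
\end{equation}
for a constant $\lambda_0$ depending only on $B$.
The map $\Phi_j:=(\phi_1^j,\dots,\phi_m^j)$ is $C\mu_j$-close to $\Phi\circ\theta_j$.
Thus, for large $j$, we can define
\[f_j:=\pi\circ\Phi_j:M_j\to B,\qquad Q_j:=q\circ\Phi_j:M_j\to\mathbb R.\]
Then $f_j$ is $C\mu_j$-close to $\theta_j$ and $|Q_j|\le C\mu_j$.

\begin{clm}\label{clm:gram}
For all $i$, $l$ and $x\in M_j$, we have
\[\langle\nabla\phi_i^j,\nabla\phi_l^j\rangle(x)=\langle\nabla\phi_i,\nabla\phi_l\rangle(f_j(x))+o(1).\]
\end{clm}

\begin{proof}
It suffices to consider a subsequence and points $x_j\to y\in B$ such that the inner products $\langle\nabla\phi_i^j,\nabla\phi_l^j\rangle(x_j)$ converge to some numbers $\Gamma_{il}$.
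Set $G_{il}:=\langle\nabla\phi_i,\nabla\phi_l\rangle(y)$.
We first show $\Gamma_{il}\le G_{il}$.

If $\chi'$ vanishes at $|a_iy|$ or $|a_ly|$, then both numbers are zero.
Otherwise the shortest paths $ya_i$ and $ya_l$ are unique.
For any $y_j\to y$, any shortest paths $y_ja_i^j$ and $y_ja_l^j$ converge to them, and the lower curvature bound implies
\[\liminf_{j\to\infty}\angle a_i^jy_ja_l^j\ge\angle a_iya_l.\]
The resulting upper bound for inner products is preserved under convex combinations.
Hence Lemma \ref{lem:smooth}(2) gives $\Gamma_{il}\le G_{il}$.

The matrix $(\Gamma_{il})$ is nonnegative definite.
Therefore, by \eqref{eq:nu},
\[0\le\sum_{i,l}\nu_i(y)\nu_l(y)\Gamma_{il}\le\sum_{i,l}\nu_i(y)\nu_l(y)G_{il}=0.\]
Since all $\nu_i(y)$ are positive, $\Gamma_{il}=G_{il}$ for all $i$ and $l$.
\end{proof}

The claim says that $d\Phi_j\,d\Phi_j^*=d\Phi\,d\Phi^*+o(1)$.
Since $\pi\circ\Phi=\mathrm{id}$ and $q\circ\Phi=0$, it follows that
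\begin{equation}\label{eq:first}
df_j\,df_j^*=\mathrm{id}+o(1),\qquad|dQ_j|=o(1).
\end{equation}
Thus $f_j$ is an $o(1)$-almost Riemannian submersion.
As $M_j$ is compact, $f_j$ is a smooth fiber bundle.

\begin{clm}\label{clm:diam}
For large $j$, every fiber $F$ of $f_j$ is connected and has intrinsic diameter at most $C\mu_j$.
\end{clm}

\begin{proof}
Let $F=f_j^{-1}(y)$ and let $\gamma:[0,L]\to M_j$ be a unit speed shortest path between two distinct points of $F$.
Since $f_j$ is $C\mu_j$-close to $\theta_j$, we have $L\le C\mu_j$.
Set $\psi_i:=(\phi_i^j\circ\gamma)'$.
By \eqref{eq:Pi}, and by Claim \ref{clm:gram} and \eqref{eq:nu}, respectively,
\[\psi_i(t)-\psi_i(0)\le\lambda_0L=o(1),\qquad\sum_i\nu_i(y)\psi_i(t)=o(1)\]
for all $t\in[0,L]$.
Since $\nu_i(y)\ge3$, we conclude that $\psi_i(t)-\psi_i(0)=o(1)$ for every $i$.
Hence, in normal coordinates at $y$, the derivative of $f_j\circ\gamma$ is constant up to $o(1)$.
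Its integral vanishes, so $df_j(\gamma'(0))=o(1)$.
By \eqref{eq:first}, $\gamma'(0)$ makes an angle $o(1)$ with $F$.
Now apply Lemma \ref{lem:chord}.
\end{proof}

\subsection{The curvature of the fibers}\label{sec:est}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We omit the index $j$ from $M_j$, $g_j$, $f_j$ and $Q_j$, and set
\[\Pi:=g+\sum_iP_i.\]
For a smooth function $h$ on an open subset of $T$, the chain rule gives
\begin{equation}\label{eq:chain}
\Hess(h\circ\Phi_j)=\sum_i\partial_ih\,(\lambda_0g-P_i)+\sum_{i,l}\partial_i\partial_lh\;d\phi_i^j\otimes d\phi_l^j.
\end{equation}
Taking $h=q$ and using \eqref{eq:q}, we find $\lambda>0$ depending only on $B$ such that
\begin{equation}\label{eq:HQ}
\Hess Q\le\lambda g-2\Pi.
\end{equation}

Let $F=f^{-1}(y)$ and let $e$ be a unit normal vector of $F$ at a point $x$.
By \eqref{eq:first}, we have $e=\nabla(\xi\circ f)(x)$ for a linear function $\xi$ of norm at most $2$ in normal coordinates at $y$.
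Since $\xi\circ f$ is constant on $F$, \eqref{eq:hess} shows that $\langle\II,e\rangle=-\Hess(\xi\circ f)$ on $T_xF$.
Taking $h=\xi\circ\pi$ in \eqref{eq:chain}, we obtain
\begin{equation}\label{eq:II}
-C_1\Pi\le\langle\II,e\rangle\le C_1\Pi\quad\text{on }T_xF,
\end{equation}
where $C_1$ depends only on $B$.

For large $j$, we have $C_1|dQ|\le1$ by \eqref{eq:first}.
Then \eqref{eq:hess}, \eqref{eq:HQ} and \eqref{eq:II} imply
\[P_F:=\lambda g-\Hess_FQ\ge2\Pi-C_1|dQ|\,\Pi\ge\Pi\quad\text{on }TF.\]
Hence \eqref{eq:II} remains true with $\Pi$ replaced by $P_F$.
By \eqref{eq:gauss} and \eqref{eq:dom},
\[R_F\ge R_M-kC_1^2\,P_F\wedge P_F.\]

Now define
\[a:=2kC_1^2,\qquad\tau:=a\lambda,\qquad\hat g:=e^{2\tau Q}(g+a\,dQ^2).\]
The constants $a$ and $\tau$ depend only on $B$, while $|Q|+|dQ|=o(1)$.
This proves (1) and shows that $a|dQ|^2\le1$ for large $j$.
We apply Proposition \ref{prop:def} with $b=0$ twice: to $N=M$ with $R_0=R_M$, and to $N=F$ with $R_0=R_M|_{\Lambda^2TF}$.
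The metric obtained in the second case is the restriction of $\hat g$ to $F$.
In both cases, \eqref{eq:sec} gives
\[\sec\ge-(1+2\tau\lambda)-o(1).\]
Together with (1) and Claim \ref{clm:diam}, this proves (2) and (3).
\end{proof}

\section{Fibers of noncritical maps}\label{sec:nc}

In this section, we prove Theorem \ref{thm:gen}(1) and Corollary \ref{cor:kpt}.
They follow from a local statement that involves no limit space and no lower volume bound.

\subsection{Noncritical systems}\label{sec:sys}

The following is a smooth version of Perelman's noncriticality (\cite[3.1]{P}; cf.\ \cite[\S5]{Fj}).

\begin{dfn}\label{dfn:nc}
Smooth functions $h_0,h_1,\dots,h_k$ on a Riemannian manifold $(M,g)$ form an \textit{$(\varepsilon,\delta,\lambda)$-noncritical system} if
\begin{enumerate}
\item $|\nabla h_i|\le1$ and $\Hess h_i\le\lambda g$ for $0\le i\le k$;
\item $\langle\nabla h_i,\nabla h_l\rangle\le\delta$ for $1\le i\neq l\le k$;
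\item $\langle\nabla h_0,\nabla h_i\rangle\le-\varepsilon$ for $1\le i\le k$.
\end{enumerate}
\end{dfn}

In this subsection, $\delta$ is sufficiently small in terms of $k$ and $\varepsilon$.

\begin{lem}\label{lem:gram}
The matrix $G=(\langle\nabla h_i,\nabla h_l\rangle)_{i,l=1}^k$ is invertible, and the entries of its inverse satisfy
\[-C\delta\le G^{il}\le C,\qquad G^{ii}\ge1.\]
\end{lem}

\begin{proof}
Write $x\in\mathbb R^k$ as $x^+-x^-$, where $x^\pm$ have nonnegative entries and disjoint supports.
Let $s^\pm$ be the sum of the entries of $x^\pm$, and put $v^\pm:=\sum_ix_i^\pm\nabla h_i$.
By Definition \ref{dfn:nc},
\[|v^\pm|\ge\varepsilon s^\pm,\qquad\langle v^+,v^-\rangle\le\delta s^+s^-.\]
Hence $\langle Gx,x\rangle=|v^+-v^-|^2\ge(\varepsilon^2-\delta)|x|^2$.
Thus $G$ is invertible and $|G^{il}|\le C$.
Furthermore, $G^{ii}\ge1/G_{ii}\ge1$.

Now let $x$ be a column of $G^{-1}$.
Then $Gx$ has nonnegative entries, so
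\[0\le\langle Gx,x^-\rangle=\langle v^+,v^-\rangle-|v^-|^2\le\delta s^+s^--\varepsilon^2(s^-)^2.\]
Therefore $s^-\le\varepsilon^{-2}\delta s^+\le C\delta$.
\end{proof}

\begin{thm}\label{thm:nc}
Let $h_0,\dots,h_k$ be an $(\varepsilon,\delta,\lambda)$-noncritical system on a Riemannian manifold $(M,g)$ with $\sec\ge-1$, not necessarily complete.
Then $h=(h_1,\dots,h_k)$ is a submersion.
Moreover, there are constants $0\le a\le C\delta$ and $0\le\tau\le C\lambda$ such that the restriction of
\[e^{2\tau h_0}(g+a\,dh_0^2)\]
to any fiber of $h$ has $\sec\ge-e^{-2\tau h_0}(1+C\lambda^2)$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:gram}, $h$ is a submersion.
Let $N$ be a fiber.
All the forms below are restricted to $TN$.
For $1\le i\le k$, set $P_i:=\lambda g-\Hess h_i\ge0$, and let $\Pi:=\sum_iP_i$.
Applying \eqref{eq:hess} to $h_1,\dots,h_k$, we get
\[\II=\sum_{i,l}G^{il}(P_l-\lambda g)\nabla h_i.\]
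By \eqref{eq:gauss}, \eqref{eq:pos} and Lemma \ref{lem:gram},
\begin{equation}\label{eq:RN}
\begin{aligned}
R_N&=R_M+\sum_{i,l}G^{il}(P_i-\lambda g)\wedge(P_l-\lambda g)\\
&\ge R_M-C\delta\,\Pi\wedge\Pi-C\lambda\,\Pi\wedge g.
\end{aligned}
\end{equation}
Here we dropped the nonnegative term $\lambda^2(\sum_{i,l}G^{il})\,g\wedge g$.

Next, set $c_l:=-\sum_iG^{il}\langle\nabla h_0,\nabla h_i\rangle$.
Lemma \ref{lem:gram} shows that $\varepsilon/2\le\varepsilon-C\delta\le c_l\le C$.
Hence, by \eqref{eq:hess},
\[\Hess_Nh_0=\Hess h_0+\sum_lc_l(\lambda g-P_l)\le\lambda_1g-\frac\varepsilon2\Pi,\]
where $\lambda_1=C\lambda$.
Thus $P:=\lambda_1g-\Hess_Nh_0\ge(\varepsilon/2)\Pi$, and \eqref{eq:RN} gives
\[R_N\ge R_M-C_2\delta\,P\wedge P-C_2\lambda\,P\wedge g\]
for some $C_2$ depending only on $k$ and $\varepsilon$.
Now apply Proposition \ref{prop:def} to $Q=h_0|_N$, with $\lambda_1$ in place of $\lambda$, $a=2C_2\delta\le1$ and $b=C_2\lambda$.
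\end{proof}

\begin{rem}\label{rem:nc}
If the gradients make pairwise angles of at least $\pi/2$, then we may take $\delta=0$, and a conformal change suffices.
Some change of the induced metric is needed even when $M$ is flat.
For example, let $M$ be the product of a small flat $2$-torus and a line.
A level set of the distance from a faraway point has edges along the cut locus.
After smoothing, one principal curvature is arbitrarily large there, while the other has the opposite sign and stays away from zero.
Thus the induced curvature has no lower bound independent of the smoothing.
\end{rem}

\subsection{Regular fibers}\label{sec:reg}

\begin{prop}\label{prop:reg}
Let $M$ be a complete $n$-dimensional Riemannian manifold with $\sec\ge-1$.
Let $u$ be a sufficiently fine smoothing of the distance coordinate of a $(k,\delta)$-strainer at $p\in M$ with length $>\ell$.
Suppose that $N:=u^{-1}(u(p))\cap B(p,\ell\delta)$ is compact.
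Then $N$ is connected and has a Riemannian metric with $\sec\ge-C\ell^{-2}$ whose distance function is $(1+\varkappa(\delta))$-bi-Lipschitz to the restriction of the distance of $M$.
\end{prop}

\begin{proof}
Let $\{(a_i,b_i)\}_{i=1}^k$ be the strainer.
Let $u_i$ and $v_i$ be smoothings of $|a_i\cdot|$ and $|b_i\cdot|$ on $\bar B(p,5\ell\delta)$, and set
\[h_i:=\frac12u_i\quad(1\le i\le k),\qquad h_0:=\frac1{2k}\sum_{i=1}^k(v_i-v_i(p)).\]
By (S1) and Lemma \ref{lem:smooth}, these form a $(1/(8k),\varkappa(\delta),C/\ell)$-noncritical system.
Let $\hat g$ be the metric on $N$ given by Theorem \ref{thm:nc}.
We have $a\le\varkappa(\delta)$, and $\tau|h_0|\le C\delta$ on $N$.
Therefore $\hat g$ has $\sec\ge-C\ell^{-2}$ and is $(1+\varkappa(\delta))$-bi-Lipschitz to the induced Riemannian metric.

By (S1), the function $u_i-|a_i\cdot|$ is $\varkappa(\delta)$-Lipschitz on $B(p,\ell\delta)$.
Hence, by (S2), a shortest path between two points of $N$ is orthogonal to the directions to $a_1,\dots,a_k$ up to $\varkappa(\delta)$.
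In other words, it makes an angle at most $\varkappa(\delta)$ with $N$.
Lemma \ref{lem:chord} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}(1) and Corollary \ref{cor:kpt}]
As explained in \S\ref{sec:str}, we may take for $F_j$ the fiber of a smoothed distance coordinate.
It is compact and its diameter in $M_j$ tends to $0$.
Thus Theorem \ref{thm:gen}(1) follows from Proposition \ref{prop:reg}.

Let $F$ be as in Definition \ref{dfn:gen}.
If $k=0$, there is nothing to prove.
Otherwise, lift the strainer formed by the points $\pm2e_i\in\mathbb R^k$.
The preceding argument applies comparison only to triangles in a ball of fixed radius about $p_j$, so the curvature bound on $B(p_j,j)$ is enough.
We obtain metrics on $F$ with $\sec\ge-C$ and diameter tending to $0$.
Hence $F$ is almost nonnegatively curved.
The converse follows by rescaling and taking $k=0$.
\end{proof}

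Since the constants in Proposition \ref{prop:reg} are uniform, we can pass to a limit.
This supplements the properties of fibers obtained in \cite[\S6]{Fj}.

\begin{cor}\label{cor:alex}
Let $(Y,p)$ be a limit of complete $n$-dimensional Riemannian manifolds with $\sec\ge-1$, possibly collapsed.
Let $\varphi$ be the distance coordinate of a $(k,\delta)$-strainer at $p$ with length $>\ell$.
Suppose that $F:=\varphi^{-1}(\varphi(p))\cap\bar B(p,\ell\delta)$ is contained in $B(p,\ell\delta/2)$.
Then $F$ is $(1+\varkappa(\delta))$-bi-Lipschitz homeomorphic to an Alexandrov space with curvature $\ge-C\ell^{-2}$.
\end{cor}

\begin{proof}
Lift the strainer to the approximating manifolds and let $N_j$ be the smoothed fibers as in Proposition \ref{prop:reg}.
Every limit point of $N_j$ lies in $F$, so $N_j$ is compact for large $j$.
Conversely, the smoothed coordinates are $\varkappa(\delta)$-almost Riemannian submersions converging to $\varphi$, so every point of $F$ is a limit of points of $N_j$.
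Equip $N_j$ with the metric of Proposition \ref{prop:reg}.
A subsequence converges to an Alexandrov space with curvature $\ge-C\ell^{-2}$, and the inclusion maps subconverge to the required homeomorphism onto $F$.
\end{proof}

\section{Neighborhoods of singular points}\label{sec:sing}

In this section, we prove Theorem \ref{thm:gen}(2).
We replace a metric sphere by a level set of the distance from a much larger sphere.
This hypersurface is almost convex, and a small conformal change makes it convex.

\begin{proof}[Proof of Theorem \ref{thm:gen}(2)]
Let $(K,o)$ be the tangent cone of $X$ at $p$.
Since the rescalings of $(X,p)$ converge to $K$, there is $r_0>0$ such that every $x$ with $0<|px|\le r_0$ admits a point $y$ with $|xy|\ge|px|/2$ and $\tilde\angle pxy>3\pi/4$.
Fix $r<r_0$.
If $r_j\to0$ sufficiently slowly, then $|p_j\cdot|$ has no critical points where $r_j/10\le|p_j\cdot|\le r$, and $(r_j^{-1}M_j,p_j)$ converges to $(K,o)$.
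From now on we use the rescaled metric, which we denote by $g$.
It has $\sec\ge-r_j^2$.

We first construct the domain.
Let $A_j$ be the metric sphere of radius $R_j$ about $p_j$.
In the cone, the distance from a point $x$ to the sphere of radius $R>|ox|$ about $o$ is $R-|ox|$.
Hence, if $R_j\to\infty$ sufficiently slowly, then
\begin{equation}\label{eq:exc}
R_j-|A_j\cdot|=|p_j\cdot|+o(1)\quad\text{on }B(p_j,20).
\end{equation}
The function $|A_j\cdot|$ is $o(1)$-concave on this ball.
Let $h$ and $Q$ be smoothings of $R_j-|A_j\cdot|$ and $|p_j\cdot|^2/2$ on $\bar B(p_j,10)$, respectively.
Then
\[\Hess h\ge-\eta_jg,\qquad\Hess Q\le2g\]
for some positive numbers $\eta_j\to0$.

Suppose $1/2\le|p_jx|\le5$.
By \eqref{eq:exc} and $o(1)$-concavity, the derivative of $|A_j\cdot|$ at $x$ along any shortest path to $p_j$ is at least $1-o(1)$.
Therefore every direction from $x$ to $p_j$ makes an angle $\pi-o(1)$ with every direction from $x$ to $A_j$.
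By Lemma \ref{lem:smooth},
\begin{equation}\label{eq:grad}
\nabla h=-\xi+o(1),\qquad\nabla Q=-|p_jx|\,\xi+o(1)
\end{equation}
for every direction $\xi$ from $x$ to $p_j$.
Set
\[U_j:=\{x\in B(p_j,10)\mid h(x)\le1\}.\]
This is a smooth compact domain.
By \eqref{eq:grad}, $\nabla h$ is gradient-like for $|p_j\cdot|$ near $\partial U_j$.
Extend it to a gradient-like field on the annulus without critical points.
Its flow lines give an isotopy from $U_j$ to the original ball $\bar B(p_j,r)$.

Next we change the metric.
Put $\tau:=\sqrt{\eta_j}$ and $\hat g:=e^{2\tau Q}g$.
Proposition \ref{prop:def}, with $\lambda=2$, $a=0$, $b=\tau$ and $R_0=R_g$, shows that $\sec_{\hat g}\ge-o(1)$ on $U_j$.
The second fundamental form of $\partial U_j$ for $g$ is $\Hess h/|\nabla h|\ge-2\eta_jg$.
The outward normal derivative of $Q$ is $1+o(1)$ by \eqref{eq:grad}.
Since $\tau\gg\eta_j$, it follows from \eqref{eq:shape} that $\partial U_j$ is strictly convex for $\hat g$.
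By \eqref{eq:gauss} and \eqref{eq:pos}, its induced metric also has $\sec\ge-o(1)$.

It remains to identify the limits.
Since $e^{2\tau Q}=1+o(1)$, we may use the metric $g$.
As subsets, $U_j$ and $\partial U_j$ converge to the closed unit ball and the unit sphere of $K$, by \eqref{eq:exc} and \eqref{eq:grad}.
The intrinsic metric of the unit sphere is that of $\Sigma_p$, which is connected since $k\ge2$.
By the lower semicontinuity of length, we only need upper bounds for the intrinsic distances.
Fix a small $\sigma>0$.

Any point of $U_j$ can be moved into $\{h\le1-\sigma\}$ along a gradient line of $h$ of length at most $\sigma+o(1)$.
Since $\Hess h\ge-\eta_jg$, shortest paths between points of this set stay in $U_j$ for large $j$.
As $\sigma$ is arbitrary, this proves the convergence of $U_j$.

For the boundary, let $\rho:\{1\le h\le2\}\to\partial U_j$ be the retraction along the flow of $V=-\nabla h/|\nabla h|^2$.
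This flow maps level sets of $h$ to level sets.
If a vector $J$ tangent to a level set is transported by it, then
\[\frac d{dt}|J|^2=2\langle\nabla_JV,J\rangle=-\frac{2\Hess h(J,J)}{|\nabla h|^2}\le o(1)|J|^2.\]
Since also $d\rho(\nabla h)=0$, we obtain $\|d\rho\|\le1+o(1)$.
Let $x_j,y_j\in\partial U_j$ converge to $\xi,\zeta\in\Sigma_p$.
Join them to the level $h=1+\sigma$ by gradient lines; the endpoints converge to the points of $K$ at distance $1+\sigma$ from $o$ in the directions $\xi$ and $\zeta$.
Join these endpoints by a broken geodesic approximating a shortest curve in the sphere of radius $1+\sigma$ in $K$.
For large $j$, the resulting path lies in $\{1\le h\le2\}$.
Applying $\rho$ to it, we get
\[\limsup_{j\to\infty}|x_jy_j|_{\partial U_j}\le(1+\sigma)|\xi\zeta|_{\Sigma_p}+2\sigma.\]
Letting $\sigma\to0$, we conclude that $\partial U_j$ converges to $\Sigma_p$.
\end{proof}

\end{document}
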